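# The Gross–Pitaevskii limit for dipolar and partially attractive Bose gases, up to the binding threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the dipolar Gross–Pitaevskii theory from the many-body Schrödinger equation in the Gross–Pitaevskii scaling. We prove convergence of the ground state energy and chemical potential, complete Bose–Einstein condensation, and convergence of the dynamics for all times. The interaction may have a hard core, an attractive well and a dipolar tail. The only structural assumption is that it lies strictly inside the set of potentials without many-body bound states. Along natural one-parameter families, this leaves only one critical coupling undecided. For short-range potentials, the same assumption gives the energy asymptotics $4\pi a\rho$ in the thermodynamic limit. This proves a 1998 conjecture of Lieb and Yngvason away from the binding threshold. We show by example that the conjecture can fail at the threshold.

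## 1. Introduction

### 1.1 The problem and previous results

Dipolar condensates are described by the equation
$$i\partial_tu=hu+(W*|u|^2)u,\qquad h=-\Delta+V,\qquad W=8\pi a\,\delta_0+bK, \tag{GP}$$
where
$$K(x)=\frac3{4\pi}\,\frac{1-3x_3^2/|x|^2}{|x|^3},\qquad \widehat K(k)=\frac{3k_3^2}{|k|^2}-1 .$$
Convolution with $K$ is a principal value and is bounded on $L^p$ for $1<p<\infty$. The energy is
$$\mathcal E(u)=\langle u,hu\rangle+\tfrac12D(|u|^2),\qquad D(\rho)=\int\rho\,(W*\rho).$$

Bao, Ben Abdallah and Cai [BBC] take (GP) as their starting point and derive lower-dimensional models in its stable range $-4\pi a\le b\le8\pi a$. (Their parameters are $\beta=4\pi a$ and $\lambda=b/2$.) The equation itself rests on the prediction of Yi and You [YY] that the true interaction can be replaced by $W$, with a scattering length $a$ that depends on the dipole moment. We prove this prediction.

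For **nonnegative** short-range potentials, the following are known.

- The energy per particle at low density $\rho$ is $4\pi a\rho(1+o(1))$ [D, LY].
- The Gross–Pitaevskii energy and condensation were established in [LSY, LS].
- The dynamics was derived in [ESY]; see [P, BK] for other proofs. These works assume an integrable potential.

For potentials that **change sign**, the best results are the following.

- For dipolar interactions scaled as $N^{3\alpha-1}w(N^\alpha x)$, Triay derived the ground state theory for $\alpha<\frac13+\frac{s}{45+42s}$, where the trap grows like $|x|^s$, and for $\alpha<2/3$ under an additional stability assumption [T1]. He derived the dynamics for $\alpha<3/8$ when $\widehat w\ge0$ [T2]. These regimes see only the Born approximation of $a$. The Gross–Pitaevskii regime is $\alpha=1$.
- Lieb and Yngvason [LY] conjectured that the formula $4\pi a\rho$ requires only a positive scattering length and the absence of many-body bound states of negative energy. Yin [Y] proved the upper bound for radial finite-range potentials. Lee [L] and Yin [Y] proved the lower bound when the negative part is sufficiently shallow or narrow. Jeblick and Pickl [JP] derived the dynamics for essentially Yin's class.

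In July 2026, Reichmann and Triay [RT] listed both the dipolar derivation and the general treatment of sign-changing potentials as open.

### 1.2 Setting

We call $w=v+w_1$ *admissible* if both parts are even and measurable on $\mathbb R^3$, and:

- $v$ has compact support and values in $[0,\infty]$;
- $w_1$ is real and bounded, and $|w_1(x)-bK(x)|\le C|x|^{-3-\eta}$ for $|x|\ge1$, with some $b\in\mathbb R$ and $\eta>0$.

Dipolar hard spheres and Lennard-Jones potentials, with or without dipoles, are admissible.

For $n$ particles write
$$T=-\sum_i\Delta_i,\qquad \Sigma[g]=\sum_{i<j}g(x_i-x_j),\qquad P_r=\Sigma[\mathbf 1_{|x|\le r}].$$
Inequalities are between quadratic forms on $H^1(\mathbb R^{3n})$, with $\infty\cdot0=0$. Call $w$ *non-binding* if $T+\Sigma[w]\ge0$ for all $n$. Our hypothesis is the strict version of this condition:
$$T+\Sigma[w]\ge\delta\,(T+P_{r_0})\quad\text{for all }n,\ \text{ with some fixed }\delta,r_0>0. \tag{S}$$
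If $w$ is non-binding, then $(1-\varepsilon)w+\varepsilon\mathbf 1_{|x|\le1}$ satisfies (S) for every $\varepsilon\in(0,1)$.

Write $\mathrm{pv}\!\int=\lim_{R\to\infty}\int_{|x|<R}$. The scattering length of the full potential, including its dipolar tail, is defined by
$$8\pi a=\inf\{\mathcal Q(f):f\text{ real},\ f-1\in\dot H^1(\mathbb R^3)\},\qquad \mathcal Q(f)=\mathrm{pv}\!\int\big(2|\nabla f|^2+wf^2\big).$$

Let $0\le V\in L^\infty_{\rm loc}(\mathbb R^3)$. Then $C_c^\infty$ is an operator core for $h$. For real $N\ge1$, put $w_N=N^2w(N\cdot)$, $v_N=N^2v(N\cdot)$ and
$$H_n=T+\sum_iV(x_i)+\Sigma[w_N].$$
Its closed form $q_n$ has domain
$$\mathcal D_n=\Big\{\Psi\in H^1(\mathbb R^{3n}):\int\Big(\sum_iV(x_i)+\Sigma[v_N]\Big)|\Psi|^2<\infty\Big\},$$
and $H_n$ is self-adjoint on the $L^2$ closure of $\mathcal D_n$. Scalar products are antilinear in the first argument.

Let $E_n=\inf\operatorname{spec}H_n$ and $E_0=0$. Replacing $\Psi$ by the square root of the symmetrization of $|\Psi|^2$ does not increase the energy. Thus $E_n$ is also the bosonic ground state energy. For normalized symmetric $\Psi$, let $\gamma_\Psi$ be its one-body density matrix, with trace one.

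### 1.3 Results

In Theorems 1–3, $w$ is admissible and satisfies (S).

**Theorem 1 (ground states).** *We have $a>0$ and $-4\pi a<b<8\pi a$. Suppose $V(x)\to\infty$ as $|x|\to\infty$. Let $u_{\rm GP}$ be the unique nonnegative minimizer of $\mathcal E$ with $\|u\|_2=1$, and let $\lambda_{\rm GP}$ be its Lagrange multiplier. For any normalized bosonic ground states $\Psi_N$ of $H_N$,*
$$\frac{E_N}N\to\mathcal E(u_{\rm GP}),\qquad E_N-E_{N-1}\to\lambda_{\rm GP},\qquad \gamma_{\Psi_N}\to|u_{\rm GP}\rangle\langle u_{\rm GP}|\ \text{ in trace norm}.$$

**Theorem 2 (dynamics).** *Let $V\ge0$ be smooth, with bounded derivatives of all orders $\ge2$; $V=0$ is allowed. Let $\Psi_N\in\mathcal D_N$ be normalized and symmetric, with $q_N(\Psi_N)\le CN$ and $\gamma_{\Psi_N}\to|u_0\rangle\langle u_0|$ in trace norm. Then for every $t\in\mathbb R$,*
$$\gamma_{e^{-itH_N}\Psi_N}\to|u(t)\rangle\langle u(t)|\quad\text{in trace norm},$$
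*where $u$ is the unique solution of (GP) in $C(\mathbb R;L^2)\cap L^4_{\rm loc}(\mathbb R;L^6)$ with $u(0)=u_0$.*

By Proposition 3.2 and approximation, such initial states exist for every normalized $u_0$ in the form domain of $h$. To my knowledge, Theorem 2 is new even for hard spheres without dipoles.

For the next result, consider $T+\Sigma[w]$ in $[0,L]^3$ with Dirichlet conditions. Let $e_-(\rho)$ and $e_+(\rho)$ be the lower and upper limits of its ground state energy per particle as $L\to\infty$ and $n/L^3\to\rho$.

**Theorem 3 (the Lieb–Yngvason conjecture below the threshold).** *If $b=0$, then $e_\pm(\rho)=4\pi a\rho\,(1+o(1))$ as $\rho\to0$.*

**Theorem 4 (scope and sharpness).**

1. *Let $v+w_1$ be admissible, with $v\ge c>0$ near the origin. There is $t_c\in(0,\infty]$ such that $v+tw_1$ satisfies (S) for $0\le t<t_c$. For each $t>t_c$, one has $E_N\le-c'N^3$ for large $N$, with $c'>0$.*
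2. *Every pair $(a,b)$ with $-4\pi a<b<8\pi a$ arises from an admissible potential satisfying (S).*
3. *There is a radial, finite-range, admissible, non-binding potential with $a>0$ for which $\limsup_{\rho\to0}e_-(\rho)/(4\pi a\rho)<1$.*

Thus the model of [BBC] is justified in the whole interior of its stable range. We obtain no convergence rates, and we do not treat magnetic fields or the thermodynamic limit with $b\ne0$.

### 1.4 Method

Standard lower bounds discard parts of the interaction, which requires a sign condition. We instead add or remove one particle together with its scattering correlations. Proposition 4.1 computes the commutator of this operation with the Hamiltonian, using only a bound on the energy per particle. Applied to ground states, it determines the chemical potential and hence the energy. Applied to time-dependent states, it gives the Liouville equation of (GP).

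The correlated test function is a many-body version of the oscillating test functions of Tartar and of Cioranescu–Murat [CM]. Using minima in correlation factors goes back to Dyson [D]. Treating hierarchies through Liouville equations follows [ALR], and the spectral cutoff in Section 7 follows [ESY].

## 2. A priori estimates

Put $S=T+P_{r_0}$. Constants in this section do not depend on $n$. For $B\subset\mathbb R^3$, let $n_B$ be the number of particles in $B$, and let $T_B$ be the form $\sum_i\int\mathbf 1_B(x_i)|\nabla_i\Psi|^2$.

**Lemma 2.1.** *Let $B$ be a ball of radius $r$ or a cube of side $r$. Let $\xi$ be real and supported in $B$, with $|\xi|\le1$ and $\int\xi=0$. For $0<\varepsilon\le1$,*
$$\sum_{i\ne j}\xi(x_i)\xi(x_j)\ge-\varepsilon\,n_B(n_B-1)-C\varepsilon^{-2}r^2T_B .$$

*Proof.* Split configuration space according to which particles lie in $B$. If $n_B-1\ge1/\varepsilon$, the left side is at least $-n_B\ge-\varepsilon n_B(n_B-1)$.

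Otherwise use the Poincaré inequality. If $\psi_B$ is the mean of $\psi$ on $B$, then
$$\Big|\int_B\xi|\psi|^2\Big|\le\int_B\big||\psi|^2-|\psi_B|^2\big|\le\varepsilon\int_B|\psi|^2+C\varepsilon^{-1}r^2\int_B|\nabla\psi|^2.$$
Apply this in $x_i$ for each ordered pair $(i,j)$ in $B$. Each $i$ occurs $n_B-1<1/\varepsilon$ times. ∎

Choose a radial $0\le\zeta\in C_c^\infty(\{|x|<1\})$ with $\int_0^\infty(\zeta*\zeta)(s,0,0)\,ds=1/(4\pi)$. Define
$$Y_R(x)=\int_R^\infty(\zeta*\zeta)(x/r)\,\frac{dr}{r^2}=R^{-1}Y_1(x/R).$$
This function is smooth and radial, and equals $1/(4\pi|x|)$ for $|x|\ge2R$. Hence $\sigma=-\Delta Y_1\in C_c^\infty$ has integral one.

Put $K_1=(\Delta-3\partial_3^2)Y_1$. It equals $K$ for $|x|\ge2$, has zero mean on every sphere about the origin, and has Fourier transform $\widehat K\widehat\sigma$. Consequently,
$$g-bK_1\in L^1\quad\Longrightarrow\quad\widehat g\in L^\infty,\quad \lim_{N\to\infty}\widehat g(k/N)=\mathrm{pv}\!\int g+b\widehat K(k)\quad(k\ne0). \tag{2.1}$$

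**Lemma 2.2.** *For $R\ge1$, $\eta>0$ and $\alpha=1,2,3$:*

(a) $P_R\le CR^3S$ *and* $\Sigma[(1+|x|)^{-3-\eta}]\le C_\eta S$;

(b) $\Sigma[-\partial_\alpha^2Y_R]\ge-CR^{-1/3}S$;

(c) $\pm\Sigma[w_1]\le CS$.

*Proof.* (a) Take nested dyadic grids of side $s_k=2^{k-1}r_0$, $k\ge0$. Put $J_k=s_k^{-3}\sum_Qn_Q(n_Q-1)$, summing over the cubes of level $k$. Then $J_0\le CP_{r_0}$.

The seven $\pm1$-valued Haar functions $\xi_\nu$ of a cube $Q$ satisfy, for $x,y\in Q$,
$$8\cdot\mathbf 1(x,y\text{ lie in the same child of }Q)=1+\sum_{\nu=1}^7\xi_\nu(x)\xi_\nu(y).$$
Lemma 2.1 with $\varepsilon_k=2^{-k/3}/8$ therefore gives
$$J_{k-1}\ge(1-7\varepsilon_k)J_k-C\varepsilon_k^{-2}s_k^{-1}T.$$
Since $\prod(1-7\varepsilon_k)>0$ and $\sum\varepsilon_k^{-2}s_k^{-1}<\infty$, we have $J_k\le CS$ uniformly in $k$.

Take the least $k$ with $s_k\ge2R$ and average over translations of the grid. Two points within distance $R$ share a cube with probability at least $1/8$. This proves the first bound. The second follows by summing over dyadic $R$.

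(b) With $\xi=\partial_\alpha\zeta$, which is odd,
$$-\partial_\alpha^2Y_R(x-y)=\int_R^\infty r^{-7}\int\xi\Big(\frac{x-z}r\Big)\xi\Big(\frac{y-z}r\Big)dz\,dr.$$
Apply Lemma 2.1 on $B=B(z,r)$ with $\varepsilon=r^{-1/3}$, after dividing $\xi$ by its supremum. By (a), $\int n_B(n_B-1)\,dz\le Cr^3P_{2r}\le Cr^6S$. Also $\int T_B\,dz\le Cr^3T$. The resulting lower bound is $-CS\int_R^\infty r^{-4/3}dr$.

(c) Part (a) controls $w_1-bK_1$ and $\sigma$. Now apply (b) to the identities
$$K_1=-\sigma-3\partial_3^2Y_1,\qquad -K_1=-2\sigma-3(\partial_1^2+\partial_2^2)Y_1.\qquad∎$$

From here through Section 8 we assume (S). Lemma 2.2 and scaling give
$$T+\Sigma[v_N]\le C\big(T+\Sigma[w_N]\big),\qquad P_s\le CNs^3\big(T+\Sigma[w_N]\big)\quad(s\ge1/N). \tag{2.2}$$
For $\Psi\in\mathcal D_n$, not necessarily symmetric, define
$$\begin{aligned}\|\Psi\|_*^2={}&\|\Psi\|^2+\max_i\int\big(|\nabla_i\Psi|^2+V(x_i)|\Psi|^2\big)\\&+\max_{i\ne j}\Big(\int v_N(x_i-x_j)|\Psi|^2+\sup_{s\ge1/N}s^{-3}\!\int_{|x_i-x_j|\le s}|\Psi|^2\Big).\end{aligned}$$
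By (2.2), normalized symmetric states with $n\ge cN$ and $q_n(\Psi)\le CN$ satisfy $\|\Psi\|_*\le C'$.

## 3. Scattering and trial states

**Lemma 3.1.** *The functional $\mathcal Q$ has a unique minimizer $f$, which is even, nonnegative and bounded.*

*Proof.* Apply (S) with $n=2$, spread out the centre of mass, and use cutoffs at infinity. This gives
$$\int(2|\nabla g|^2+wg^2)\ge2\delta\int|\nabla g|^2$$
on the Hilbert space $\{g\in\dot H^1:\int vg^2<\infty\}$. Since $w_1\in L^{3/2}$, the form on the left is bounded and coercive on this space.

Write $f=f_0+g$, where $f_0$ is smooth, vanishes on $\operatorname{supp}v$, and equals one outside a ball. Since $w_1\in L^{6/5}$, the Lax–Milgram theorem gives a unique minimizer. It satisfies
$$\int(2\nabla f\cdot\nabla g+wfg)=0 \tag{3.1}$$
for all $g$ in the above space. Uniqueness shows that $f$ is even and $f=|f|$.

Test (3.1) with $\varphi\min(f/\varepsilon,1)$, where $0\le\varphi\in C_c^\infty$. Drop the nonnegative terms and let $\varepsilon\to0$. This gives $-2\Delta f+w_1f\le0$ weakly. The local bound for subsolutions [GT, Theorem 8.17] and $f-1\in L^6$ imply $f\in L^\infty$. ∎

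Fix a smooth radial $0\le\chi\le1$, equal to one for $|x|\le1$ and zero for $|x|\ge2$. For $\ell\ge1$ so large that $\operatorname{supp}v\subset\{|x|<\ell\}$, put $\chi_\ell=\chi(\cdot/\ell)$ and
$$f_\ell=1+\chi_\ell(f-1),\qquad U_\ell=w_1(1-\chi_\ell)-4\nabla f\cdot\nabla\chi_\ell+2(1-f)\Delta\chi_\ell .$$
Then $U_\ell\in L^2$ and $U_\ell-bK_1\in L^1$. The quantities $\|f_\ell\|_\infty$, $\|\nabla f_\ell\|_2$ and $\int vf_\ell^2$ are bounded uniformly in $\ell$. Testing (3.1) with $\chi_\ell g$ gives
$$\int(2\nabla f_\ell\cdot\nabla g+wf_\ell g)=\int U_\ell g\qquad\Big(g\in H^1,\ \int v|g|^2<\infty\Big). \tag{3.2}$$

As $\ell\to\infty$,
$$\mathcal Q(f_\ell)\to8\pi a,\qquad\|U_\ell\|_{6/5}\to0,\qquad c_\ell:=\mathrm{pv}\!\int U_\ell\to8\pi a. \tag{3.3}$$
The first limit holds because $f_\ell-f\to0$ in $\dot H^1$ and vanishes on $\operatorname{supp}v$. The second follows from Hölder's inequality:
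$$\|U_\ell\|_{6/5}\le\|w_1\|_{L^{6/5}(|x|>\ell)}+C\|\nabla f\|_{L^2(|x|>\ell)}+C\|1-f\|_{L^6(|x|>\ell)}.$$
For the third, take $g=f_\ell\chi_R$ in (3.2) and let $R\to\infty$. This yields $c_\ell-\mathcal Q(f_\ell)=\int U_\ell(1-f_\ell)\to0$.

In the rest of this section and in Section 4, $r=2\ell/N$. Constants in $O_\ell(\cdot)$ may depend on $\ell$.

**Proposition 3.2.** *Let $u\in C_c^\infty$, $\|u\|_2=1$, and $n/N\to m>0$. There are normalized symmetric $\Psi_N\in\mathcal D_n$, supported in $(\operatorname{supp}u)^n$, with*
$$\|\Psi_N-u^{\otimes n}\|\to0,\qquad q_n(\Psi_N)/N\to\mathcal E(\sqrt m\,u).$$

*Proof.* For a pair $p=\{i,j\}$, put $f_p=f_\ell(N(x_i-x_j))$, $w_p=w_N(x_i-x_j)$ and $\mathbf 1_p=\mathbf 1(|x_i-x_j|\le r)$. Write $\nabla f_p$ for the gradient in $x_i$. Take $\Psi=Gu^{\otimes n}$, where
$$G=\min\big(1,\min_pf_p\big)\,\max\big(1,\max_pf_p\big).$$
Then $0\le G\le C\min(1,f_p)$ for every $p$, and $|G-1|\le C\sum_p\mathbf 1_p$.

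Let $\mathbb E$ denote expectation for $|u^{\otimes n}|^2$. Since $\mathbb E\sum_p\mathbf 1_p\le Cn^2r^3=O_\ell(N^{-1})$, we have $\|\Psi-u^{\otimes n}\|\to0$. For the same reason, the one-body terms without derivatives of $G$ equal $n\langle u,hu\rangle+O_\ell(1)$. The kinetic cross terms are at most $Cn^2N^{-2}\|\nabla f_\ell\|_1=O_\ell(1)$.

We have $G=f_p$ wherever no other pair is within distance $r$. Hence the remaining terms satisfy
$$\Big|\sum_i|\nabla_iG|^2+\sum_pw_pG^2-\sum_p\big(2|\nabla f_p|^2+w_pf_p^2\big)\Big|\le C\sum_{p\ne p'}\big(|\nabla f_p|^2+|w_p|f_p^2\big)\mathbf 1_{p'}.$$
The integral of $|\nabla f_p|^2+|w_p|f_p^2$ over a fixed ball is $O_\ell(N^{-1}\log N)$. Thus the right side has expectation $O_\ell(n^4r^3N^{-1}\log N)=O_\ell(\log N)$, including the terms where $p$ and $p'$ overlap.

Applying (2.1) to $g=2|\nabla f_\ell|^2+wf_\ell^2$, we find
$$q_n(\Psi)/N\to\mathcal E(\sqrt m\,u)+\tfrac12m^2\big(\mathcal Q(f_\ell)-8\pi a\big)\|u\|_4^4.$$
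Let $\ell\to\infty$ sufficiently slowly with $N$, and normalize. ∎

**Corollary 3.3.** *There is $c>0$ with $\widehat W\ge c$. In particular, $a>0$ and $-4\pi a<b<8\pi a$.*

*Proof.* Insert the states of Proposition 3.2, with $V=0$, into the second inequality of (2.2). With $\rho=|u|^2$, this gives
$$m^2s^{-3}\iint_{|x-y|\le s}\rho(x)\rho(y)\le C\big(m\|\nabla u\|^2+\tfrac12m^2D(\rho)\big).$$
Let $m\to\infty$ and then $s\to0$. We obtain $D(\rho)\ge c\|\rho\|_2^2$, with $c$ independent of $u$. Now compress $u$ in the direction of a unit vector $e$. By dominated convergence in Fourier space, $D(\rho)/\|\rho\|_2^2\to\widehat W(e)$. ∎

## 4. Adding or removing one particle

Write the coordinates of $n+1$ particles as $(x,X)$, with $X=(x_1,\dots,x_n)$. Put
$$f_j=f_\ell(N(x-x_j)),\quad w_j=w_N(x-x_j),\quad U_j=N^2U_\ell(N(x-x_j)),\quad\mathbf 1_j=\mathbf 1(|x-x_j|\le r).$$
The gradient $\nabla f_j$ is taken in $x$. Define
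$$F(x,X)=\min(1,f_1,\dots,f_n)\,\max(1,f_1,\dots,f_n).$$
With constants independent of $n$, $N$ and $\ell$, we have almost everywhere
$$\begin{gathered}0\le F\le C\min(1,f_j),\qquad|F-1|^2\le C\sum_j\mathbf 1_j,\\|\nabla_jF|\le C|\nabla f_j|,\qquad|\nabla_xF|\le C\max_j|\nabla f_j|,\qquad\nabla_xF=-\sum_j\nabla_jF.\end{gathered}\tag{4.1}$$
Moreover, $F=f_j$ on the open set where $\mathbf 1_k=0$ for all $k\ne j$.

For $\phi\in C_c^\infty(\mathbb R^3)$, define mutually adjoint operators by
$$(A_\phi\Psi)(X)=\int\bar\phi(x)F(x,X)\Psi(x,X)\,dx,\qquad(A_\phi^*\Phi)(x,X)=\phi(x)F(x,X)\Phi(X).$$
Let $A_\phi^0$ be the same operator as $A_\phi$, with $F$ replaced by one.

Assume $n\le C_0N$. We have $\int(|\nabla f_j|^2+v_N(x-x_j)f_j^2)\,dx\le C/N$. Together with (4.1), the product rule and Cauchy–Schwarz, this shows that $A_\phi$ and $A_\phi^*$ map the form domains to each other, and that
$$\|A_\phi\Psi\|_*\le C\|\Psi\|_*,\qquad\|A_\phi^*\Phi\|_*\le C\|\Phi\|_*,\qquad\|A_\phi-A_\phi^0\|_{L^2\to L^2}=O_\ell(N^{-1}). \tag{4.2}$$
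Here $C$ does not depend on $N$ or $\ell$.

Define the commutator form
$$\mathcal C_\phi(\Phi,\Psi)=q_{n+1}(A_\phi^*\Phi,\Psi)-q_n(\Phi,A_\phi\Psi).$$
Let $W_\Lambda\in C_0(\mathbb R^3)$ have Fourier transform $\widehat W\mathbf 1_{|k|\le\Lambda}$, and put
$$\mathcal M_\phi^\Lambda(\Phi,\Psi)=\Big\langle\Big((h\phi)(x)+\phi(x)\frac1N\sum_jW_\Lambda(x-x_j)\Big)\Phi,\ \Psi\Big\rangle .$$
For fixed $\Lambda$, this form is bounded on $L^2\times L^2$ uniformly in $N$.

**Proposition 4.1.** *Let $\Lambda\ge1$. Taking the supremum over $n\le C_0N$ and $\|\Phi\|_*,\|\Psi\|_*\le1$,*
$$\limsup_{N\to\infty}\ \sup\big|\mathcal C_\phi(\Phi,\Psi)-\mathcal M_\phi^\Lambda(\Phi,\Psi)\big|\le C\big(\|U_\ell\|_{6/5}+|c_\ell-8\pi a|+\Lambda^{-1/4}\big).$$
*The constant does not depend on $\ell$ or $\Lambda$. No permutation symmetry is assumed.*

*Proof.* All potential terms involving only $X$ cancel in $\mathcal C_\phi$. So do the terms $\bar\phi F\nabla_j\bar\Phi\cdot\nabla_j\Psi$. With $d_j=\nabla_x-\nabla_j$, what remains is $I_1+I_2+I_3$, where
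$$I_1=\int F\bar\Phi\,(\nabla\bar\phi\cdot\nabla_x\Psi+V\bar\phi\Psi),\qquad I_2=-\sum_j\int\bar\phi\,\Psi\,\nabla_jF\cdot\nabla_j\bar\Phi,$$
$$I_3=\sum_j\int\bar\phi\bar\Phi\,\big(-\nabla_jF\cdot d_j\Psi+w_jF\Psi\big).$$

*Step 1: $I_1$ and $I_2$.* Since $\int|F-1|^2dx\le Cnr^3$,
$$I_1=\langle(h\phi)\otimes\Phi,\Psi\rangle+O_\ell(N^{-1}).$$
Also $\|\mathbf 1_j\Psi\|\le r^{3/2}$, so Cauchy–Schwarz gives
$$\sum_j\int|\nabla f_j|\,(|\Phi|+|\nabla_j\Phi|)\,|\Psi|\le CnN^{-1/2}r^{3/2}=O_\ell(N^{-1}). \tag{4.3}$$
In particular, $I_2=O_\ell(N^{-1})$.

*Step 2: triple collisions.* We replace $F$ by $f_j$ in the $j$-th term of $I_3$. The integrand changes only where $\mathbf 1_k=1$ for some $k\ne j$. There are two cases.

Suppose first that $|x-x_j|\le r$. Then $X$ lies in the set
$$B_j=\{X:|x_j-x_k|\le2r\text{ for some }k\ne j\},$$
and $\|\mathbf 1_{B_j}\Phi\|\le(8nr^3)^{1/2}=O_\ell(N^{-1})$. By (4.1), the change in the integrand is at most
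$$C\,\mathbf 1_{B_j}\mathbf 1_j|\Phi|\,\big(|\nabla f_j||d_j\Psi|+|w_j|f_j|\Psi|\big).$$
We have
$$\int\mathbf 1_j\big(|\nabla f_j|^2+|w_j|f_j^2\big)dx=O_\ell(N^{-1}),\qquad\int\big(|d_j\Psi|^2+\mathbf 1_j|w_j||\Psi|^2\big)=O_\ell(1).$$
Cauchy–Schwarz and summation over $j$ give the error $O_\ell(nN^{-1}N^{-1/2})=O_\ell(N^{-1/2})$.

Suppose next that $|x-x_j|>r$. The gradient terms vanish and $f_j=1$. If $\mathbf 1_k=1$, then $r+|x_j-x_k|\le3|x-x_j|$, so
$$|w_j|\le CN^{-1}(r+|x_j-x_k|)^{-3}.$$
Dyadic summation and $\|\Phi\|_*\le1$ give $\int(r+|x_j-x_k|)^{-6}|\Phi|^2\le Cr^{-3}$. Hence $\|\mathbf 1_k(1-\mathbf 1_j)w_j\Phi\|_{L^2(dx\,dX)}\le C/N$. The total error in this case is at most
$$C\sum_{j\ne k}\|\mathbf 1_k\Psi\|\,N^{-1}\le Cn^2r^{3/2}N^{-1}=O_\ell(N^{-1/2}).$$
We conclude that
$$I_3=\sum_j\int\bar\phi\bar\Phi\,\big(\nabla f_j\cdot d_j\Psi+w_jf_j\Psi\big)+O_\ell(N^{-1/2}).$$

*Step 3: the scattering equation.* At fixed midpoint $(x+x_j)/2$, the operator $d_j$ is twice the gradient in $x-x_j$. Thus (3.2) gives
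$$\int\big(\nabla f_j\cdot d_j(\bar\phi\bar\Phi\Psi)+w_jf_j\bar\phi\bar\Phi\Psi\big)=\int U_j\bar\phi\bar\Phi\Psi .$$
For $\Phi\in C_c^\infty$ this follows from Fubini's theorem. It extends by continuity to all $\Phi\in H^1$, because $\nabla f_\ell$, $v^{1/2}f_\ell$, $w_1$ and $U_\ell$ belong to $L^2(\mathbb R^3)$. The terms in which $d_j$ falls on $\bar\phi\bar\Phi$ are controlled by (4.3). Hence
$$I_3=\sum_j\int U_j\bar\phi\bar\Phi\Psi+O_\ell(N^{-1/2}).$$

*Step 4: averaging.* Let $Z=N^3U_\ell(N\cdot)-W_\Lambda$, so that $\widehat Z(k)=\widehat U_\ell(k/N)-\widehat W_\Lambda(k)$. It remains to estimate
$$\mathcal R=\int\bar\Phi\,\bar\phi\Psi\,\frac1N\sum_jZ(x-x_j).$$
Duality between $H^1$ and $H^{-1}$ in $x$, followed by Cauchy–Schwarz in $X$, gives
$$|\mathcal R|^2\le C\iint\frac{|\widehat Z(k)|^2}{1+|k|^2}\,\Big|\frac1N\sum_je^{-ik\cdot x_j}\Big|^2|\Phi(X)|^2\,dk\,dX .$$
Expand the square. The diagonal terms contribute at most
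$$\frac CN\int\frac{|\widehat Z(k)|^2}{1+|k|^2}dk\le C\int\frac{|\widehat U_\ell(k)|^2}{|k|^2}dk+\frac{C\Lambda}N\le C\|U_\ell\|_{6/5}^2+\frac{C\Lambda}N.$$

For $i\ne j$, let $p_{ij}$ be the density of $x_i-x_j$ under $|\Phi|^2$. Minkowski's inequality and the embedding $H^1\subset L^4$ in $x_i$ give $\|p_{ij}\|_2\le C$. Integration in $X$ turns the $(i,j)$ term into $\widehat p_{ij}(k)$. The off-diagonal terms therefore contribute at most
$$C\Big(\int\frac{|\widehat Z(k)|^4}{(1+|k|^2)^2}dk\Big)^{1/2}.$$
By (2.1), $\widehat Z$ converges pointwise and boundedly to $c_\ell-8\pi a+\widehat W\mathbf 1_{|k|>\Lambda}$ as $N\to\infty$. So the limit of the last expression is at most $C(|c_\ell-8\pi a|^2+\Lambda^{-1/2})$. ∎

In every application we let $N\to\infty$, then $\ell\to\infty$, then $\Lambda\to\infty$. By (3.3), (4.2) and Proposition 4.1, we may first replace $\mathcal C_\phi$ by $\mathcal M_\phi^\Lambda$, and then replace each $A$ in its arguments by $A^0$.

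## 5. Limit measures

We use the weak quantum de Finetti theorem ([LNR, Theorem 2.2]; see also [AN]). For normalized symmetric $n$-body states with $n\to\infty$, there are a subsequence and a phase-invariant probability measure $\mu$ on the unit ball of $L^2(\mathbb R^3)$ with the following property. For every $k$, the $k$-body density matrices converge weak-$*$ to $\int|u^{\otimes k}\rangle\langle u^{\otimes k}|\,d\mu(u)$. These limits determine $\mu$.

Suppose also that $\|\Psi_N\|_*\le C$. Then
$$\langle\Psi_N,O_1\otimes\dots\otimes O_k\,\Psi_N\rangle\to\int\prod_i\langle u,O_iu\rangle\,d\mu \tag{5.1}$$
whenever each $O_i$ is compact or is multiplication by a function $g\in C_0$. Indeed, $g\,\mathbf 1(-\Delta\le R^2)$ is compact, and $\|\mathbf 1(-\Delta_i>R^2)\Psi_N\|\le C/R$. Lower semicontinuity gives $\int\|\nabla u\|^2d\mu\le\liminf\|\nabla_1\Psi_N\|^2$ and $\int\langle u,hu\rangle d\mu\le C$.

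For $x$ in a compact set, $W_\Lambda(x-y)$ is a uniform limit of finite sums of products $g(x)\tilde g(y)$ with $g,\tilde g\in C_0$. Thus (5.1) also identifies the limits of all the expressions involving $\mathcal M_\phi^\Lambda$ below.

**Lemma 5.1.** *If $n/N\to m>0$ and $\|H_n\Psi_N\|\le MN$, then $\int\|u\|_6^4\,d\mu\le C(M,m)$.*

*Proof.* Choose finitely many $0\le\omega_i\in C_c^\infty$ with $\|\omega_i\|_{3/2}\le1$. Put
$$G(X)=\Big(1+\max_i\frac1n\sum_j\omega_i(x_j)\Big)^{1/2},\qquad g(u)=1+\max_i\int\omega_i|u|^2 .$$
By (5.1) and polynomial approximation, $\|G^2\Psi_N\|^2\to J:=\int g^2d\mu<\infty$.

Since $\sum_j|\nabla_jG|^2=O(1/n)$, the localization identity gives
$$q_n(G\Psi_N)=\operatorname{Re}\langle G^2\Psi_N,H_n\Psi_N\rangle+O(1/n).$$
By (2.2) and symmetry,
$$\limsup\big(\|G\Psi_N\|^2+\|\nabla_1(G\Psi_N)\|^2\big)\le CJ^{1/2},$$
where $C$ does not depend on the $\omega_i$.

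Now apply (5.1) and lower semicontinuity to a subsequence of $G\Psi_N/\|G\Psi_N\|$. Since $g(u)\le1+C\|\nabla u\|^2$ by Sobolev's inequality, we obtain
$$J=\lim\langle G\Psi_N,G^2\,G\Psi_N\rangle\le CJ^{1/2}.$$
Thus $J\le C^2$. As the $\omega_i$ exhaust a dense set, $g(u)$ increases to $1+\|u\|_6^2$. ∎

Write $\mathcal N(u)=(W*|u|^2)u$. Then $\|\mathcal N(u)\|_2\le C\|u\|_6^3$. Also $W_\Lambda*|u|^2\to W*|u|^2$ in $L^2$, with norms bounded by $C\|u\|_4^2$. Dominated convergence therefore justifies $\Lambda\to\infty$ in the integrals below.

## 6. Ground states: proof of Theorem 1

Assume $V\to\infty$. Then $h$ and $H_n$ have compact resolvent. For real $\rho\in L^2$, the operator $h_\rho=h+W*\rho$ has a simple lowest eigenvalue $\lambda_1(\rho)$, with a positive eigenfunction. We use the identity
$$\mathcal E(u)-\lambda\|u\|^2=\langle u,(h_\rho-\lambda)u\rangle+\tfrac12D(|u|^2-\rho)-\tfrac12D(\rho). \tag{6.1}$$
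By Corollary 3.3, it has the following consequence:

> $(\dagger)$ If $u$ is a lowest eigenfunction of $h_{|u|^2}$, with eigenvalue $\lambda$, then up to a phase it is the unique minimizer of $\mathcal E-\lambda\|\cdot\|^2$.

The direct method gives a normalized minimizer $u_{\rm GP}\ge0$. It is a nonnegative eigenfunction of $h_{u_{\rm GP}^2}$, hence a lowest one. So $(\dagger)$ applies with $\lambda=\lambda_{\rm GP}\ge0$, and $u_{\rm GP}$ is unique.

Let $\Psi_N$ be normalized symmetric ground states of $H_n$, with $n/N\to m>0$. Proposition 3.2 gives $0\le E_n\le CN$, so Section 5 applies. Since $h$ has compact resolvent, along a subsequence
$$\gamma_{\Psi_N}\to\gamma=\int|u\rangle\langle u|\,d\mu$$
in trace norm, and $\mu$ is carried by the unit sphere. Put $\rho=m\int|u|^2d\mu\in L^2$.

**Lemma 6.1.** *Along this subsequence,*
$$\limsup(E_{n+1}-E_n)\le\lambda_1(\rho)\le\operatorname{tr}(h_\rho\gamma)\le\liminf(E_n-E_{n-1}).$$

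*Proof.* The middle inequality is the variational principle.

*Adding a particle.* The eigenvalue equation gives $q_n(\Psi_N,A_\phi A_\phi^*\Psi_N)=E_n\|A_\phi^*\Psi_N\|^2$. Since $E_{n+1}$ is the infimum without any symmetry restriction,
$$(E_{n+1}-E_n)\|A_\phi^*\Psi_N\|^2\le\mathcal C_\phi(\Psi_N,A_\phi^*\Psi_N).$$
Here $\|A_\phi^*\Psi_N\|\to\|\phi\|$. In the iterated limit, the right side tends to $\langle\phi,h_\rho\phi\rangle$. Optimizing over $\phi\in C_c^\infty$ proves the first inequality.

*Removing a particle.* In the same way,
$$\mathcal C_\phi(A_\phi\Psi_N,\Psi_N)=E_n\|A_\phi\Psi_N\|^2-q_{n-1}(A_\phi\Psi_N)\le(E_n-E_{n-1})\|A_\phi\Psi_N\|^2.$$
For any real $\lambda>\liminf(E_n-E_{n-1})$, Proposition 4.1 and (5.1) therefore give
$$\operatorname{Re}\int\langle u,\phi\rangle\big(\langle h\phi,u\rangle+m\langle\phi,\mathcal N(u)\rangle\big)d\mu\le\lambda\int|\langle\phi,u\rangle|^2d\mu .$$
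By Lemma 5.1, $\|\mathcal N(u)\|_2$ is $\mu$-integrable. We may thus extend this inequality to all $\phi$ in the operator domain of $h$, and sum over an eigenbasis of $h$. The result is
$$\int\big(\langle u,hu\rangle+mD(|u|^2)\big)d\mu\le\lambda.$$
Since $D$ is convex, the left side is at least $\operatorname{tr}(h_\rho\gamma)$. ∎

For $\lambda\ge0$, define
$$\Omega_N(\lambda)=\frac1N\inf_{n\ge0}(E_n-\lambda n),\qquad\Omega(\lambda)=\inf_u\big(\mathcal E(u)-\lambda\|u\|^2\big).$$

**Lemma 6.2.** $\liminf_{N\to\infty}\Omega_N(\lambda)\ge\Omega(\lambda)$.

*Proof.* Choose a ball $B$ outside which $V\ge\lambda+1$. By (2.2),
$$H_n\ge\frac cNn_B(n_B-1)+(\lambda+1)(n-n_B)\ge(\lambda+1)n-C_\lambda N.$$
So $\Omega_N(\lambda)$ is attained at some $n_N(\lambda)\le C_\lambda N$, with a bound locally uniform in $\lambda$. Both $\Omega_N$ and $\Omega$ are finite, continuous, concave and nonincreasing, and both vanish at zero. For finiteness of $\Omega$, use Corollary 3.3. Moreover,
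$$\Omega_N(\lambda)=-\int_0^\lambda\frac{n_N(s)}N\,ds .$$

Let $s>0$ be a point of differentiability of $\Omega$. Suppose $n_N(s)/N\to m>0$ along a subsequence. Minimality of $n=n_N(s)$ means that
$$E_n-E_{n-1}\le s\le E_{n+1}-E_n.$$
Lemma 6.1 then forces $\lambda_1(\rho)=\operatorname{tr}(h_\rho\gamma)=s$. Hence $\gamma$ is the projection onto the normalized lowest eigenfunction $u$ of $h_\rho$, and $\rho=m|u|^2$. By $(\dagger)$, $\sqrt m\,u$ attains $\Omega(s)$, so $m=-\Omega'(s)$.

Thus $\limsup n_N(s)/N\le-\Omega'(s)$ for almost every $s$. Integrate and use Fatou's lemma. ∎

*End of the proof.* Let $n/N\to1$. Lemma 6.2 gives
$$\liminf E_n/N\ge\Omega(\lambda_{\rm GP})+\lambda_{\rm GP}=\mathcal E(u_{\rm GP}).$$
Proposition 3.2 gives the matching upper bound.

This energy convergence also holds for the trap $V+t\omega$, where $\omega\in C_c^\infty$ is real, since adding a constant makes that trap nonnegative. By (6.1) and Corollary 3.3, every normalized $u$ satisfies
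$$\mathcal E(u)\ge\mathcal E(u_{\rm GP})+c\big\||u|^2-u_{\rm GP}^2\big\|_2^2.$$
The perturbed minimum is therefore at least $\mathcal E(u_{\rm GP})+t\int\omega u_{\rm GP}^2-Ct^2$. Use the unperturbed many-body ground state as a trial state for the perturbed Hamiltonian. For each limiting density $\rho$, this gives
$$t\int\omega\rho\ge t\int\omega u_{\rm GP}^2-Ct^2.$$
Letting $t\to0$ from both sides shows that $\rho=u_{\rm GP}^2$.

Finally, apply Lemma 6.1 with $n=N$ and with $n=N-1$. Along any subsequence on which $\gamma_{\Psi_N}\to\gamma$,
$$\lambda_{\rm GP}\le\operatorname{tr}(h_{u_{\rm GP}^2}\gamma)\le\liminf(E_N-E_{N-1})\le\limsup(E_N-E_{N-1})\le\lambda_{\rm GP}.$$
The lowest eigenvalue is simple, so $\gamma=|u_{\rm GP}\rangle\langle u_{\rm GP}|$. Every subsequence has a further subsequence of this kind. Together with Corollary 3.3, this proves Theorem 1. ∎

## 7. Dynamics: proof of Theorem 2

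We use two published results.

**Strichartz estimate** [C, §§2.7 and 9.2]. For $V$ as in Theorem 2 and intervals $I\ni0$ of length at most one,
$$\Big\|\int_0^te^{-i(t-s)h}g(s)\,ds\Big\|_{L^4(I;L^3)}\le C\|g\|_{L^{4/3}(I;L^{3/2})}.$$

**Superposition principle** [AT, Theorem 7.1]. Let $(\mu_t)$ be a weakly continuous family of probability measures on $\mathbb R^{\mathbb N}$, for $t$ in a bounded open interval. Let $c=(c_i)$ be a Borel vector field with $\iint|c_i|\,d\mu_t\,dt<\infty$ for each $i$. Suppose $\partial_t\mu_t+\operatorname{div}(c\mu_t)=0$ when tested against smooth cylindrical functions. Then the $\mu_t$ are the time marginals of a probability measure on paths that are coordinatewise absolutely continuous and solve $\dot y=c(y)$.

*Step 1: uniqueness for (GP).* If $u\in L^4_tL^6_x$, then $\mathcal N(u)\in L^{4/3}_tL^2_x$. So the Duhamel formula makes sense in $L^2$. It conserves $\|u\|_2$, since $\langle u,\mathcal N(u)\rangle$ is real.

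For two solutions $u,\tilde u$ in the stated class, Hölder's inequality gives
$$\|\mathcal N(u)-\mathcal N(\tilde u)\|_{L^{4/3}L^{3/2}}\le C\big(\|u\|_{L^4L^6}^2+\|\tilde u\|_{L^4L^6}^2\big)\|u-\tilde u\|_{L^4L^3}.$$
The last norm is finite by interpolation, and its prefactor is small on short intervals. The Strichartz estimate proves uniqueness. Existence will follow in Step 4.

*Step 2: energy cutoff.* For large $M$, let $\widetilde\Psi_N$ be the normalization of $\mathbf 1(H_N\le MN)\Psi_N$. Since $H_N\ge0$,
$$\|\widetilde\Psi_N-\Psi_N\|\le CM^{-1/2}. \tag{7.1}$$
Put $\Psi_t=e^{-itH_N}\widetilde\Psi_N$. Then $\|H_N\Psi_t\|\le MN$ and $\|\Psi_t\|_*\le C_M$ for all $t$.

*Step 3: the Liouville equation.* Take $\phi_i,\psi_i\in C_c^\infty$ for $1\le i\le k$. Put $\mathbf A=A_{\phi_1}\cdots A_{\phi_k}$ and $\mathbf A'=A_{\psi_1}\cdots A_{\psi_k}$. Then
$$i\frac d{dt}\langle\mathbf A'\Psi_t,\mathbf A\Psi_t\rangle=q_N(\mathbf A^*\mathbf A'\Psi_t,\Psi_t)-\overline{q_N(\mathbf A'^*\mathbf A\Psi_t,\Psi_t)}. \tag{7.2}$$
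Telescoping expresses the first term on the right as
$$q_{N-k}(\mathbf A'\Psi_t,\mathbf A\Psi_t)+\sum_{i=1}^k\mathcal C_{\phi_i}\big(A^*_{\phi_{i-1}}\cdots A^*_{\phi_1}\mathbf A'\Psi_t,\ A_{\phi_{i+1}}\cdots A_{\phi_k}\Psi_t\big). \tag{7.3}$$
The second term has the analogous expansion, and the two terms containing $q_{N-k}$ cancel exactly.

By (4.2) and Proposition 4.1, the derivative in (7.2) is bounded uniformly in $t$ and large $N$, for fixed $\ell$. By (4.2), the differentiated quantity is within $o(1)$ of a matrix element of the $k$-body density matrix. The Arzelà–Ascoli theorem and a diagonal argument give a subsequence along which all density matrices converge weak-$*$ for every $t$.

Let $\mu_t$ be the de Finetti measures. Their polynomial moments are continuous in $t$, and Lemma 5.1 gives
$$\sup_t\int\|u\|_6^4\,d\mu_t\le C_M. \tag{7.4}$$

We now pass to the limit in (7.3). In the sum defining $\mathcal M_{\phi_i}^\Lambda$, the indices belonging to the first $k$ particles contribute $O_\Lambda(1/N)$. The others are handled by symmetry and (5.1). The $i$-th commutator therefore has the iterated limit
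$$\int\prod_l\overline{\langle\psi_l,u\rangle}\ \prod_{l\ne i}\langle\phi_l,u\rangle\ \big(\langle h\phi_i,u\rangle+\langle\phi_i,\mathcal N(u)\rangle\big)\,d\mu_t. \tag{7.5}$$
The errors in Proposition 4.1 are uniform in $t$, so dominated convergence allows this passage to the limit under time integrals.

Choose an orthonormal basis $(e_j)\subset C_c^\infty$ whose span is a core for $h$. Use the real and imaginary parts of $\langle e_j,u\rangle$ to embed the unit ball as a closed subset of $\mathbb R^{\mathbb N}$. Define the Borel vector field
$$c_j(u)=-i\big(\langle he_j,u\rangle+\langle e_j,\mathcal N(u)\rangle\big)$$
for $u\in L^6$ in the unit ball, and set it to zero elsewhere. Its components are integrable by (7.4).

Equations (7.2)–(7.5) say that
$$\int p\,d\mu_t-\int p\,d\mu_0=\int_0^t\!\int dp(u)[c(u)]\,d\mu_s\,ds$$
for every phase-invariant monomial $p$ in the complex coordinates and their conjugates. For all other monomials, both sides vanish by phase invariance of $\mu_s$. Polynomials are $C^1$-dense on bounded finite-dimensional sets, so the continuity equation holds.

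*Step 4: conclusion.* Apply the superposition principle on an arbitrary interval $(-t_0,t_0)$. Almost every path stays in the unit ball. By (7.4) and Fubini's theorem, it belongs to $L^4_tL^6_x$. It solves (GP) weakly against a core for $h$, with forcing in $L^1_tL^2_x$. It therefore satisfies the Duhamel formula and is continuous in $L^2$.

Every de Finetti measure of the original states $\Psi_N$ is carried by the circle $\{e^{i\theta}u_0\}$. Hence (7.1) gives
$$\int|\langle u_0,u\rangle|^{2k}d\mu_0\ge1-CM^{-1/2}\quad\text{for every }k.$$
Letting $k\to\infty$ shows that $\mu_0$ gives this circle mass at least $1-CM^{-1/2}$.

In particular, a solution $u(t)$ starting at $u_0$ exists on $(-t_0,t_0)$. By Step 1, $\mu_t$ gives mass at least $1-CM^{-1/2}$ to $\{e^{i\theta}u(t)\}$. The argument applies to every subsequence, so (7.1) yields
$$\liminf_{N\to\infty}\big\langle u(t),\gamma_{e^{-itH_N}\Psi_N}u(t)\big\rangle\ge1-CM^{-1/2}.$$
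Let $M\to\infty$. Since $\|u(t)\|_2=1$, trace norm convergence follows. ∎

## 8. The thermodynamic limit: proof of Theorem 3

Now $b=0$. Fix $m>0$ and put $N=(m/\rho)^{1/2}$. We let $L\to\infty$, then $\rho\to0$, then $m\to\infty$.

**Upper bound.** Let $u\in C_c^\infty((0,1)^3)$ be normalized, and put $k=\lfloor\rho N^3\rfloor+1$. Then $k/N\to m$. Divide the box into cubes of side $N$. In $\lfloor n/k\rfloor$ of them, place the rescaled $k$-particle state of Proposition 3.2. For large $L$, there are enough unused cubes to hold the fewer than $k$ remaining particles, one per cube. Their cost per particle vanishes as $L\to\infty$.

The supports in different cubes are separated by a distance of order $N$. Their interaction contributes $O(kN^{-3-\eta})=o(\rho)$ per particle. Therefore
$$\limsup_{\rho\to0}\frac{e_+(\rho)}\rho\le\frac{\|\nabla u\|^2}m+4\pi a\|u\|_4^4.$$
Let $m\to\infty$, and then let $\|u\|_4^4\to1$.

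**Lower bound.** Fix $0<\varepsilon<1$. Choose a smooth real $\theta$, supported in a cube $Q$ of volume $1+\varepsilon$, with $\sum_{z\in\mathbb Z^3}\theta(x-z)^2=1$. For $y\in[0,1]^3$, put $\theta_z(x)=\theta(x/N-z-y)$. Given a normalized $n$-particle state $\Psi$ in the box, define
$$\Psi_{\mathbf z}=\Psi\prod_i\theta_{z_i}(x_i),\qquad\mathbf z\in(\mathbb Z^3)^n.$$
Then $\sum_{\mathbf z}\|\Psi_{\mathbf z}\|^2=1$. The localization identity gives
$$\begin{aligned}&\int_{[0,1]^3}\sum_{\mathbf z}\Big\langle\Psi_{\mathbf z},\Big(T+\sum_{i<j,\ z_i=z_j}w(x_i-x_j)\Big)\Psi_{\mathbf z}\Big\rangle dy\\&\qquad\le\big\langle\Psi,\big(T+\Sigma[w\,\tau(\cdot/N)]\big)\Psi\big\rangle+C_\varepsilon\frac n{N^2},\end{aligned}\tag{8.1}$$
where $\tau(x)=\int\theta(y)^2\theta(x+y)^2dy$.

We have $0\le\tau\le1$, and $\tau(0)\ge1/|Q|\ge1-\varepsilon$ by Cauchy–Schwarz. Since $v\ge0$ and $\tau$ is continuous,
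$$w\,\tau(\cdot/N)\le w+C(\varepsilon+o(1))(1+|x|)^{-3-\eta/2}\qquad(N\to\infty).$$
By Lemma 2.2(a) and (S), the right side of (8.1) is at most
$$(1+C\varepsilon+o(1))\,\langle\Psi,(T+\Sigma[w])\Psi\rangle+C_\varepsilon n/N^2.$$

To bound the left side, take $\lambda=8\pi am$ and the trap $V=(\lambda+|x|^2)\mathbf 1_{Q^c}$. After rescaling, a group of $k$ particles with the same label is supported where $V=0$. Its energy is therefore at least
$$N^{-2}E_k\ge N^{-2}\big(\lambda k+N\Omega_N(\lambda)\big).$$
At most $(L/N+3)^3$ labels occur, and $\Omega_N\le0$. Dividing by $n\rho$ and letting $L\to\infty$ gives
$$(1+C\varepsilon+o(1))\frac{e_-(\rho)}\rho+\frac{C_\varepsilon}m\ge\frac\lambda m+\frac{\Omega_N(\lambda)}{m^2}.$$

Dropping the kinetic energy and minimizing pointwise gives
$$\Omega(\lambda)\ge-\frac{|Q|\lambda^2}{16\pi a}=-4\pi a(1+\varepsilon)m^2.$$
By Lemma 6.2,
$$(1+C\varepsilon)\liminf_{\rho\to0}\frac{e_-(\rho)}\rho\ge4\pi a(1-\varepsilon)-\frac{C_\varepsilon}m .$$
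Let $m\to\infty$ and then $\varepsilon\to0$. ∎

## 9. Scope and sharpness: proof of Theorem 4

**Part 1.** The set of $t\ge0$ for which $v+tw_1$ is non-binding is an interval containing zero. Let $t_c$ be its supremum. For small $r_0$ we have $T+\Sigma[v]\ge c(T+P_{r_0})$, so Lemma 2.2(c) gives $t_c>0$. If $0\le t<t'<t_c$, then
$$T+\Sigma[v+tw_1]\ge(1-t/t')\,(T+\Sigma[v]),$$
which implies (S).

If $t>t_c$, some compactly supported $k$-particle state has negative unscaled energy. Place $\lfloor N/k\rfloor$ copies of it, and the remaining single particles, on a grid of spacing of order $N^{2/3}$ in a cube of side $N$. Each pair from different groups has interaction $O(N^{-2})$, so the total interaction between groups is $O(1)$. The unscaled energy is thus at most $-cN+C$. Rescaling multiplies it by $N^2$, and the trap adds $O(N)$.

**Part 2.** Let $v$ be the hard core of radius one. For $\beta>0$, take
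$$w_1=-3\beta\,\partial_3^2Y_R\qquad\text{or}\qquad w_1=-3\beta(\partial_1^2+\partial_2^2)Y_R.$$
In the first case $b=\beta$ and $\mathrm{pv}\!\int w_1=\beta$. In the second, $b=-\beta$ and $\mathrm{pv}\!\int w_1=2\beta$. By Lemma 2.2(b), for large $R$ all the potentials $v+tw_1$ with $0\le t\le1$ satisfy (S).

Testing $\mathcal Q$ with $(1-1/|x|)_+$ at $t=1$ gives
$$0<8\pi a\le8\pi+\mathrm{pv}\!\int w_1+O(\beta/R).$$
Choosing first $\beta$ and then $R$ large makes $b/(8\pi a)$ arbitrarily close to $1$ in the first case and to $-1/2$ in the second.

The scattering length is a finite infimum of affine functions of $t$, hence continuous on $[0,1]$. So every ratio in $(-1/2,1)$ is attained. Finally, the dilation $w\mapsto s^2w(s\cdot)$ preserves (S) and divides both $a$ and $b$ by $s$.

**Part 3.** Take
$$w(x)=\begin{cases}+\infty,&|x|<\frac12\ \text{ or }\ 1<|x|<3,\\-\kappa,&\frac12\le|x|\le1,\\0,&|x|\ge3.\end{cases}$$
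On allowed configurations, $|x_i-x_j|\le1$ is an equivalence relation. Call its classes clusters. The inner hard core bounds their size. Regions of configuration space with different cluster partitions are a positive distance apart, so the quadratic form splits over partitions.

For $k\ge2$, let $\epsilon_k$ be the lowest kinetic energy of the internal motion of a $k$-cluster, with $\epsilon_k=\infty$ if there is no such state. Finite values are attained by Rellich's theorem, and $\epsilon_2<\infty$. Choose
$$\kappa=\min_{k\ge2}\ \epsilon_k\Big/\binom k2 .$$
Every cluster then has nonnegative energy, so $w$ is non-binding. The region $\frac12\le|x|\le1$ contributes zero to $\inf\mathcal Q$, so $a=3$. For some $k\ge2$, there is a $k$-cluster state of internal energy exactly zero.

Put all particles into such clusters, and keep the centres of mass at distance at least $5$. The clusters then do not interact. Their centres form a hard-sphere gas with scattering length $5$, density $\rho/k$ and kinetic operator $-k^{-1}\Delta$. Theorem 3 for hard spheres gives
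$$e_-(\rho)\le\frac{20\pi\rho}{k^3}(1+o(1))\le\frac5{24}\,4\pi a\rho\,(1+o(1)).\qquad∎$$
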